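# Learning the Closest Fermionic Gaussian State under Arbitrary Mismatch, with Application to Slater Determinants and Product States

Claude

*Autonomous unpublished manuscript*

## Abstract

We study agnostic tomography of free fermions. Given copies of an arbitrary $n$-mode state, the task is to find a pure Gaussian state whose fidelity is within $\varepsilon$ of the best possible. A pure Gaussian state is described by an orthogonal matrix, so this amounts to estimating an orthogonal matrix from contaminated data. Adapting a scheme from spherical regression, we hard-threshold the number of modes that disagree with the current estimate, locate the correction in a subspace of bounded dimension, and refit by polar decomposition.

If the optimal fidelity is at least $\tau$, the method takes time $\mathrm{poly}(n)\,(2/\varepsilon)^{\mathrm{poly}(1/\tau)}$. This is polynomial in $n$ and $1/\varepsilon$ for every fixed $\tau>0$. With no assumption on the state, a variant uses $\mathrm{poly}(n,1/\varepsilon)$ copies and time $\mathrm{poly}(n)\,2^{\mathrm{poly}(1/\varepsilon)}$. The same bounds hold for the closest Slater determinant and the closest product state.

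## 1 Introduction

Efficient tomography usually assumes that the unknown state belongs to the class being fitted. States of interacting systems, and states prepared on noisy devices, rarely do. One then wants the member of the class that fits best, with a guarantee that survives a large misfit. We solve this problem for pure fermionic Gaussian states. We begin with the motivation and then place the result among earlier work.

### 1.1 Mean-field description of interacting fermions

Gaussian states are the ground states of quadratic fermionic Hamiltonians. They include Slater determinants and BCS states, and they are the outputs of matchgate circuits. For a state $\rho$, put

$$F(g)=\langle g|\rho|g\rangle,\qquad \mathrm{OPT}=\max_{g\ \text{pure Gaussian}}F(g).$$

The maximizer is the best mean-field description of $\rho$ in fidelity, and $\mathrm{OPT}$ measures how nearly free the fermions are. *Agnostic tomography* asks for a Gaussian $\widehat g$ with $F(\widehat g)\ge \mathrm{OPT}-\varepsilon$.

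An exactly Gaussian state can be learned by estimating its covariance matrix (Aaronson and Grewal, 2023; Bittel et al., 2025). Remark 1 shows that this estimator can have exponentially small fidelity even when $\mathrm{OPT}\ge0.99$. General methods need only polynomially many copies (Bădescu and O'Donnell, 2021), but take exponential time.

### 1.2 Agnostic tomography as orthogonal regression with mismatch

Grewal et al. (2024) introduced agnostic tomography and raised the question of which learnable classes admit it efficiently. Chen et al. (2025) treated stabilizer states. For product states of $n$ qubits, Bakshi et al. (2025) obtained time $n^{\mathrm{poly}(1/\varepsilon)}$ in general and polynomial time when the optimum exceeds $5/6$. They also proved NP-hardness at inverse-polynomial accuracy. For Slater determinants of $k$ particles in $n$ modes, Paul, Zhao and Dai (2026) obtained time $n^{\mathrm{poly}(k,1/\varepsilon)}$. To our knowledge, the problem for Gaussian states has remained open, even for constant $\varepsilon$.

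We give one algorithm for all three of these classes. Its exponent of $n$ is an absolute constant, and it is polynomial in $1/\varepsilon$ at every constant level of optimal fidelity.

The plan comes from Shi, Li and Cai (2018). To estimate an orthogonal matrix from mismatched pairs of unit vectors, they take the polar factor of the contaminated cross-product, flag mismatched pairs by hard-thresholding, and refit on the remainder. Here the cross-product is a fermionic covariance matrix. The thresholded quantity is the number of modes in which a copy of $\rho$ disagrees with the current estimate.

That scheme alone handles small contamination (Proposition 1). When contamination dominates, we show that the error of the current estimate lies almost entirely in a computable subspace whose dimension does not depend on $n$. The proof combines the first-order condition at the optimum with a bound of Christiansen (2024) on two-body density matrices.

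Several other ideas are borrowed.

- Bakshi et al. (2025) maintain a small cover of good candidates, truncate to few excitations, and enumerate a low-dimensional subspace.
- Chen et al. (2025) use post-selection to improve fidelity.
- Arulandu et al. (2025) connect agnostic tomography with robust statistics.
- Searching the leading eigenspace of a second-moment matrix is familiar from list-decodable estimation (Diakonikolas et al., 2021).

Section 2 presents the method and Section 3 its guarantees. Section 4 treats Slater determinants and product states, and Section 5 discusses limitations. All proofs are in the Supplementary Material.

## 2 Method

### 2.1 Notation

We identify $n$ modes with $n$ qubits by the Jordan–Wigner transformation. The Majorana operators $c_1,\dots,c_{2n}$ are Hermitian and satisfy $c_ac_b+c_bc_a=2\delta_{ab}$. A *quadratic operator* is a complex linear combination of the products $c_ac_b$, which include the identity.

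We write $\langle Q\rangle_h=\langle h|Q|h\rangle$ and $\langle X,Y\rangle=\sum_{ij}\overline{X_{ij}}Y_{ij}$. The symbols $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ denote the vector or operator norm, the Frobenius norm and the trace norm. The letter $C$ denotes absolute constants, and $\tau,\varepsilon,\beta\in(0,1/2]$.

Running time counts copies of $\rho$, two-qubit gates and arithmetic operations. Matrix decompositions are treated as exact polynomial-time operations.

### 2.2 Model Assumptions

The density operator $\rho$ is arbitrary. All structure lies in the class being fitted.

#### 2.2.1 Gaussian states and the polar decomposition

The covariance matrix of a unit vector $\psi$ is $\Gamma_\psi=(\frac i2\langle[c_a,c_b]\rangle_\psi)_{a,b}$. We use the following standard facts (Bravyi, 2005; Jiang et al., 2018).

- The map $g\mapsto\Gamma_g$ is a bijection from pure Gaussian states, up to phase, onto the real antisymmetric orthogonal $2n\times2n$ matrices.
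- From $\Gamma_g$ one can compute operators $a_1,\dots,a_n$, linear in the $c_a$, that satisfy the canonical anticommutation relations and annihilate $g$. A circuit of $O(n^2)$ gates turns them into the standard annihilation operators.
- If $Q$ is Hermitian and quadratic, then $e^{isQ}g$ is Gaussian for real $s$.

The *coordinates of $\psi$ relative to $g$* are the antisymmetric matrix $\kappa_{ij}=\langle a_ia_j\rangle_\psi$ and the Hermitian matrix $\gamma_{ij}=\langle a_i^\dagger a_j\rangle_\psi$. The families $(a_i,a_i^\dagger)$ and $(c_a/\sqrt2)$ differ by a unitary matrix. Hence there is a real-linear isometry $\Lambda_g$, for the Frobenius norms, such that

$$\Gamma_\psi=\Gamma_g+\sqrt8\,\Lambda_g(\kappa,\gamma).\tag{1}$$

On Gaussian states we use the metric $d(g,h)=\|\Gamma_g-\Gamma_h\|_F/\sqrt8\le\sqrt n$. If $h$ has coordinates $(\kappa,\gamma)$ relative to $g$, then $d(g,h)^2=\|\kappa\|_F^2+\|\gamma\|_F^2$.

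Given arbitrary matrices $(\kappa',\gamma')$, take their antisymmetric and Hermitian parts, respectively, and form $G$ by the right side of (1). Write

$$G=O\Big(\bigoplus_j s_jJ\Big)O^\top,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$

with $O$ orthogonal and $s_j\ge0$. The polar factor $O(\bigoplus_jJ)O^\top$ is the covariance matrix of a Gaussian state, which we call $\mathcal U_g(\kappa',\gamma')$.

**Lemma 1.** If a Gaussian $h$ has coordinates $(\kappa,\gamma)$ relative to $g$, then

$$d\big(\mathcal U_g(\kappa',\gamma'),h\big)\le2\|(\kappa',\gamma')-(\kappa,\gamma)\|_F.$$

#### 2.2.2 The mismatch count

The number of modes that disagree with $g$ is the observable

$$N_g=\sum_ia_i^\dagger a_i=\frac n2-\frac i4\sum_{a,b}(\Gamma_g)_{ab}\,c_ac_b.\tag{2}$$

Let $P_{g,t}$ be its spectral projector for $[0,t]$. The measurement $\{P_{g,t},I-P_{g,t}\}$ has a polynomial-size circuit: change basis, compare the Hamming weight with $t$ reversibly, and undo the computation. Note that $F(g)=\operatorname{tr}(\rho P_{g,0})$.

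**Lemma 2.** Let $g,h$ be Gaussian and $D=d(g,h)^2$.

(a) $\langle N_g\rangle_h=D$ and $1-|\langle g|h\rangle|^2\le D$. In particular, $|F(g)-F(h)|\le d(g,h)$.

(b) $\langle N_g^2\rangle_h\le D^2+2D$.

(c) If $t\ge2$ and $D>0$, then $\|P_{g,t}P_{h,t}\|\le6\sqrt t/d(g,h)$.

Thresholding also controls fourth moments, by the following published result.

**Lemma 3** (Christiansen, 2024). If $\psi$ is a unit vector with $N_g\psi=k\psi$, then

$$\sum_{i,j,p,q}\big|\langle a_j^\dagger a_i^\dagger a_pa_q\rangle_\psi\big|^2\le5k^2 .$$

#### 2.2.3 Stationary states

Call a Gaussian $h$ *stationary* if

$$\langle h|Q\rho|h\rangle=F(h)\,\langle Q\rangle_h\quad\text{for every quadratic operator }Q.\tag{3}$$

This is the analogue of the maximum-overlap condition of quantum chemistry (Kutzelnigg and Smith, 1964).

**Lemma 4.** Let $\mathfrak g$ be a complex space of quadratic operators that contains $N_h$ and is closed under adjoints and commutators. Suppose $s\mapsto F(e^{isQ}h)$ is maximal at $0$ for every Hermitian $Q\in\mathfrak g$. Then the identity in (3) holds for all $Q\in\mathfrak g$. In particular, every maximizer of $F$ is stationary.

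A *target* is a stationary Gaussian state $h$ with $F(h)\ge\tau$. The algorithm approximates all targets at once.

### 2.3 Iterative thresholded polar refinement

The routine $\mathrm{Refine}(g,r,\delta)$ takes a current estimate $g$, a radius $r>0$ and a factor $\delta\in(0,1)$. Put

$$\zeta=\delta\tau/32,\qquad m=\max(r,1),\qquad t=\lceil2(r^2+2)/\zeta^2\rceil+2\le 9m^2/\zeta^2.\tag{4}$$

**Step I: hard-thresholding.** Let $P=P_{g,t}$, and let $\sigma=P\rho P$ be the retained part of the state. Estimate

$$S_{ij}=\operatorname{tr}(\sigma a_i^\dagger a_j),\qquad M_{kl,ij}=\operatorname{tr}(\sigma a_j^\dagger a_i^\dagger a_ka_l),\qquad u_{ij}=\operatorname{tr}(P_{g,2}\,\rho\,P_{g,2}\,a_ia_j),$$

each with Frobenius error at most $\zeta^2\min(r,1)$, and with $\widehat S$ Hermitian. Define $M'_{kl,ij}=-M_{il,kj}$, and define $\widehat M'$ from $\widehat M$ in the same way. Both $M$ and $M'$ act as linear maps on $n\times n$ matrices.

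**Step II: locating the correction.** Let $V_1$ be the span of $\widehat u$ and the right singular vectors of $\widehat M$ with singular value above $\zeta^2m^2$. Define $V_2$ as follows.

- If $r\ge1/\zeta$, it is the span of the right singular vectors of $\widehat M'$ with singular value above $\zeta^2m^2$.
- If $r<1/\zeta$, it is $\{\Pi X\Pi:X\in\mathbb C^{n\times n}\}$, where $\Pi$ is the spectral projector of $\widehat S$ for eigenvalues above $2\zeta^2$.

**Step III: refitting.** Cover the ball of radius $r$ in $V_1\times V_2$ to within $\delta r/4$ by a cubic grid. Return $\mathcal U_g(\kappa',\gamma')$ for every grid point $(\kappa',\gamma')$.

A second routine keeps the list short. For a list $\mathcal C$ and $s\ge1$, $\mathrm{Prune}(\mathcal C,s)$ estimates $\operatorname{tr}(\rho P_{g,16s^2/\tau})$ to within $\tau/16$ for each $g\in\mathcal C$. It discards the states whose estimate is below $\tau/2$. Of the rest, it returns a maximal subset with pairwise distances at least $192s\tau^{-3/2}$.

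The full algorithm sets $\delta=\tau^{3/2}/400$. It starts from $r=\sqrt n$ and the list $\mathcal L$ containing only the vacuum.

1. While $r\ge1/\delta$, replace $\mathcal L$ by $\mathrm{Prune}\big(\bigcup_{g\in\mathcal L}\mathrm{Refine}(g,r,\delta),\,\delta r\big)$, and replace $r$ by $r/2$.
2. While $r>\varepsilon$, replace $\mathcal L$ by $\bigcup_{g\in\mathcal L}\mathrm{Refine}(g,r,\delta)$, and replace $r$ by $\delta r$.
3. Return $\mathcal L$.

Every measurement acts on a single copy of $\rho$.

## 3 Theoretical Properties

### 3.1 Properties of the plain thresholded estimator

We first examine thresholding and refitting without Step II, which is the direct analogue of the scheme of Shi, Li and Cai (2018). Take $\zeta=1/24$ and define $t$ as in (4). Estimate $K_{ij}=\operatorname{tr}(\sigma a_ia_j)$ and $S$, each with Frobenius error at most $\zeta r$. Put $g'=\mathcal U_g(\widehat K,\widehat S)$.

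**Proposition 1.** Let $h$ be Gaussian with $F(h)\ge1-\eta$, where $0<\eta\le10^{-7}$. If $d(g,h)\le r$, then

$$d(g',h)\le r/2+432\sqrt\eta .$$

Hence $O(\log(n/\eta))$ rounds give a Gaussian $\widehat g$ with $1-|\langle\widehat g|h\rangle|^2\le C\eta$.

**Remark 1.** Thresholding is essential. Let $n$ be even and $\eta\le1/2$. Mix the vacuum, with weight $1-\eta$, and the Gaussian state $\big((|00\rangle+|11\rangle)/\sqrt2\big)^{\otimes n/2}$, with weight $\eta$. On each pair of modes, the polar factor of the raw covariance matrix normalizes the Bloch vector $(\eta,0,1-\eta)$. The resulting state has fidelity $e^{-\Omega(\eta^2n)}$ with $\rho$, although $\mathrm{OPT}\ge1-\eta$.

### 3.2 Properties of the refinement step

With Step II, the error contracts at any level of contamination and has no floor.

**Theorem 1.** Suppose the estimates in Step I have the stated accuracy. Then:

- $\mathrm{Refine}(g,r,\delta)$ returns at most $\exp\{C\zeta^{-12}\log(1/\zeta)\}$ states.
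- Every target $h$ with $d(g,h)\le r$ is within distance $\delta r$ of one of them.

The stated accuracy is attained with probability $1-\beta$ from $\mathrm{poly}(n,1/\zeta,1/\min(r,1))\log(1/\beta)$ copies.

**Remark 2.** The Frobenius bound of Lemma 3 is what makes the list size independent of $n$. The trace of $M$ can be of order $t^2$, which would allow the number of relevant singular vectors to grow with $r$.

### 3.3 Properties of the final estimator

**Theorem 2.** Let $\rho$ be any $n$-mode state. With probability at least $1-\beta$, the algorithm finishes in time

$$n^{C}\,(2/\varepsilon)^{C\tau^{-31}}\log(1/\beta)\tag{5}$$

and returns at most $(2/\varepsilon)^{C\tau^{-31}}$ Gaussian states, such that every target is within distance $\varepsilon$ of one of them.

**Corollary 1.** If $\mathrm{OPT}\ge\tau$, then with probability at least $1-\beta$ one can find a Gaussian $\widehat g$ with $F(\widehat g)\ge\mathrm{OPT}-\varepsilon$ in time (5), using single-copy measurements.

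Taking $\tau=\varepsilon$ removes the assumption, since any output is acceptable when $\mathrm{OPT}<\varepsilon$. Joint measurements then reduce the number of copies to a polynomial.

**Corollary 2.** For every $\rho$, with probability at least $0.99$ one can find a Gaussian $\widehat g$ with $F(\widehat g)\ge\mathrm{OPT}-\varepsilon$ from $\mathrm{poly}(n,1/\varepsilon)$ copies in time $n^C\,2^{\mathrm{poly}(1/\varepsilon)}$.

**Remark 3.** Estimating $F(\widehat g)$ also estimates $\mathrm{OPT}$. Thus one can distinguish $\mathrm{OPT}\ge b$ from $\mathrm{OPT}\le a$ in polynomial time for any constants $0<a<b\le1$.

## 4 Application: Slater Determinants and Product States

Partition the modes into groups $G_1,\dots,G_L$ and fix integers $0\le k_\ell\le|G_\ell|$. Let $\mathcal S$ be the class of Slater determinants having $k_\ell$ orbitals supported in $G_\ell$ for each $\ell$.

**Corollary 3.** Corollaries 1 and 2 remain true when the maximum defining $\mathrm{OPT}$ is taken over $\mathcal S$ and the output is required to lie in $\mathcal S$.

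### 4.1 The closest Slater determinant

With one group, $\mathcal S$ is the class of all $k$-particle Slater determinants. The bound $n^{\mathrm{poly}(k,1/\varepsilon)}$ of Paul, Zhao and Dai (2026) improves to $n^C2^{\mathrm{poly}(1/\varepsilon)}$, uniformly in $k$.

### 4.2 The closest product state

Encode each of $L$ qudits of dimension $q$ as one particle in its own group of $q$ modes. This unary encoding is an efficient isometry, and it maps the product states onto $\mathcal S$ with all $k_\ell=1$. The closest product state can therefore be learned in time $(Lq)^C2^{\mathrm{poly}(1/\varepsilon)}$.

For qubits, this removes the dependence on $\varepsilon$ from the exponent of $L$ in Bakshi et al. (2025). It also extends their polynomial-time regime from optimal fidelity above $5/6$ to every positive constant.

**Remark 4.** Bakshi et al. (2025) show that estimating the optimal product-state fidelity to inverse-polynomial accuracy is NP-hard. By the reduction behind Corollary 3, the bound in Theorem 2 cannot be replaced by $\mathrm{poly}(n,1/\tau,1/\varepsilon)$ unless $\mathrm{NP}\subseteq\mathrm{BQP}$.

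## 5 Discussion

Thresholding the mismatch count gives the retained state moments of the same scale as the current error, up to factors depending on $\tau$. Stationarity then confines the error to a few directions, and the polar decomposition returns the corrected estimate to the model. Together these steps solve agnostic tomography for pure fermionic Gaussian states.

The constants and the exponent $31$ are not optimized. The result is a complexity bound, and we report no numerical experiments. Remark 4 concerns the task of listing all targets; we do not prove hardness for the Gaussian maximum alone. Fitting *mixed* Gaussian states is not covered, because our argument uses purity in both (3) and Lemma 2.

---

# Supplementary Material

## A Proof of supporting lemmas

Fix $g$ with modes $a_i$, and write $N=N_g$. For an $n\times n$ matrix $B$, put

$$A(B)=\sum_{ij}\overline{B_{ij}}\,a_ia_j,\qquad T(B)=\sum_{ij}\overline{B_{ij}}\,a_i^\dagger a_j .$$

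A state $h$ with coordinates $(\kappa,\gamma)$ has $\langle A(B)\rangle_h=\langle B,\kappa\rangle$ and $\langle T(B)\rangle_h=\langle B,\gamma\rangle$.

**Lemma A.1.** For $Q\in\{A(B),T(B)\}$ and every $\psi$,

$$\|Q\psi\|\le\|B\|_F\,\|N^{1/2}\psi\|,\qquad\|Q^\dagger\psi\|\le\|B\|_F\,\|(N+2)^{1/2}\psi\|.$$

*Proof.* The anticommutation relations give $\|\sum_iv_ia_i\|\le\|v\|$, and likewise for the adjoint. Therefore

$$\|Q\psi\|\le\sum_j\|B_{\cdot j}\|\,\|a_j\psi\|\le\|B\|_F\|N^{1/2}\psi\|.$$

This also covers $T(B)^\dagger=T(B^\dagger)$.

The operator $A(B)$ maps the eigenspace $N=k+2$ to the eigenspace $N=k$ with norm at most $\|B\|_F\sqrt{k+2}$. Its adjoint has the same norm on $N=k$, and the images of different eigenspaces are orthogonal. ∎

*Proof of Lemma 1.* Taking antisymmetric and Hermitian parts is an orthogonal projection that fixes $(\kappa,\gamma)$. So

$$\|G-\Gamma_h\|_F\le\sqrt8\,\|(\kappa',\gamma')-(\kappa,\gamma)\|_F.$$

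The polar factor is a nearest orthogonal matrix to $G$ (Schönemann, 1966). It is thus at least as close to $G$ as $\Gamma_h$ is, and the triangle inequality finishes the proof. ∎

*Proof of Lemma 2.* (a) By (2), $\langle N_g\rangle_h=n/2-\langle\Gamma_g,\Gamma_h\rangle/4=D$. Since $I-|g\rangle\langle g|\preceq N_g$, we have $1-|\langle g|h\rangle|^2\le D$. The nonzero eigenvalues of $|g\rangle\langle g|-|h\rangle\langle h|$ are $\pm(1-|\langle g|h\rangle|^2)^{1/2}$, which gives the last claim.

(b) Let $\psi$ be a unit vector with coordinates $(\kappa',\gamma')$. By (1) and (2),

$$\langle N_h-N_g\rangle_\psi=-\tfrac14\langle\Gamma_h-\Gamma_g,\Gamma_\psi\rangle=D-2\operatorname{Re}\big(\langle\kappa,\kappa'\rangle+\langle\gamma,\gamma'\rangle\big).$$

Hence

$$N_h=N_g+D-X,\qquad X=A(\kappa)+A(\kappa)^\dagger+2T(\gamma).\tag{A.1}$$

In particular $N_hg=Dg-A(\kappa)^\dagger g$, and the two terms are orthogonal. Lemma A.1 gives $\|N_hg\|^2\le D^2+2D$. Now exchange $g$ and $h$.

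(c) Take unit vectors $\psi$ and $\chi$ in the ranges of $P_{g,t}$ and $P_{h,t}$, respectively. By Lemma A.1,

$$\|X\psi\|\le2(\|\kappa\|_F+\|\gamma\|_F)\sqrt{t+2}\le4\sqrt{Dt}.$$

Also $\|N_g\psi\|\le t$ and $\|N_h\chi\|\le t$. Thus (A.1) gives $D|\langle\chi|\psi\rangle|\le2t+4\sqrt{Dt}$. This proves the claim when $D\ge t$, and otherwise the claim is trivial. ∎

*Proof of Lemma 4.* Let $Q\in\mathfrak g$ be Hermitian and put $\chi=(Q-\langle Q\rangle_h)h$. Normal ordering in the modes of $h$ shows that $N_h\chi=2\chi$. The derivative of $F(e^{isQ}h)$ at $0$ equals $2\operatorname{Im}\langle\chi|\rho|h\rangle$, so this quantity vanishes.

The Hermitian operator $Q'=\frac i2[N_h,Q]$ belongs to $\mathfrak g$ and satisfies $Q'h=i\chi$. Applying the same argument to $Q'$ shows that the real part vanishes too. So $\langle\chi|\rho|h\rangle=0$, which is (3) for $Q$. Hermitian elements span $\mathfrak g$, and (3) is linear in $Q$. ∎

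## B Tail analysis of the mismatch count

**Proposition B.1.** Let $\zeta\in(0,1]$, let $t$ be as in (4), and put $P=P_{g,t}$. If $h$ is Gaussian with $d(g,h)\le r$, and $Q\in\{A(B),T(B)\}$ with $\|B\|_F=1$, then

$$\|(I-P)Q^\dagger h\|\le\zeta r .$$

*Proof.* The operator $Q^\dagger$ raises $N$ by $0$ or $2$. Only the component of $h$ with $N>t-2$ therefore contributes. On that component, $N+2\le2N^2/(t-2)$. Lemmas A.1 and 2(b) give

$$\|(I-P)Q^\dagger h\|^2\le\frac{2\langle N^2\rangle_h}{t-2}\le\frac{2r^2(r^2+2)}{t-2}\le\zeta^2r^2.\qquad∎$$

## C Proof of theorems and corollaries

### C.1 Proof of Proposition 1

Let $Q\in\{A(B),T(B)\}$ with $\|B\|_F=1$. Since $Q$ does not raise $N$, we have $PQP=QP$. Proposition B.1 then gives

$$|\langle Q\rangle_h-\langle PQP\rangle_h|\le\zeta r.$$

Moreover $\|\rho-|h\rangle\langle h|\|_1\le2\sqrt\eta$, and $\|PQP\|\le\sqrt t\le3m/\zeta$ by Lemma A.1. Hence

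$$|\operatorname{tr}(\sigma Q)-\langle Q\rangle_h|\le\zeta r+6\sqrt\eta\,m/\zeta .$$

Taking the supremum over $B$ and adding the estimation error shows that $\|\widehat K-\kappa\|_F$ and $\|\widehat S-\gamma\|_F$ are each at most $2\zeta r+6\sqrt\eta\,m/\zeta$. By Lemma 1,

$$d(g',h)\le r/4+432\sqrt\eta\,(r+1)\le r/2+432\sqrt\eta .$$

Iterate from $r=\sqrt n$ and apply Lemma 2(a). ∎

### C.2 Proof of Theorem 1

*Estimation.* After the change of basis, a product of at most four operators $a_i,a_i^\dagger$ is a combination of at most 16 Pauli strings. The moduli of its coefficients sum to at most one.

To estimate $\operatorname{tr}(P\rho PW)$ for a Pauli string $W$, first measure $P$. Record $0$ on rejection, and otherwise record the outcome of measuring $W$. Hoeffding's inequality and a union bound over the $O(n^4)$ entries give the stated number of copies.

*Dimension.* The tensor $M$ depends only on the part of $\sigma$ that is block diagonal with respect to $N$. That part is a combination of pure states with at most $t$ particles, with nonnegative weights summing to at most one. Lemma 3 and the triangle inequality give $\|M\|_F\le\sqrt5\,t$. Hence

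$$\|\widehat M'\|_F=\|\widehat M\|_F\le22m^2/\zeta^2.$$

Each of these two maps has at most $484\zeta^{-8}$ singular values above $\zeta^2m^2$.

If $r<1/\zeta$, then $S\succeq0$ and $\operatorname{tr}S\le t\le9\zeta^{-4}$. The matrix $S$ has at least $\operatorname{rank}\Pi$ eigenvalues above $\zeta^2$, so $\operatorname{rank}\Pi\le9\zeta^{-6}$.

In both cases $V_1\times V_2$ has dimension $k\le C\zeta^{-12}$. The grid has at most $(C\sqrt k/\delta)^{2k}$ points, which proves the bound on the list.

*Basic inequality.* Fix a target $h$ with $d(g,h)\le r$ and coordinates $(\kappa,\gamma)$. For $Q\in\{A(B),T(B)\}$ with $\|B\|_F=1$, put $e(Q)=\|QP\rho^{1/2}\|_F$. Then

$$e(Q)^2=\operatorname{tr}(\sigma Q^\dagger Q),\qquad\|QP\rho\|\le e(Q).$$

Insert $I=P+(I-P)$ between $Q$ and $\rho$ in (3). Proposition B.1 gives

$$\tau|\langle Q\rangle_h|\le|\langle h|QP\rho|h\rangle|+\zeta r\le e(Q)+\zeta r.\tag{C.1}$$

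*The matrix $\kappa$.* Let $B\perp V_1$ have unit norm, and take $Q=A(B)$. Then

$$e(Q)^2=\langle B,MB\rangle\le\|\widehat MB\|_F+\zeta^2\le2\zeta^2m^2 .$$

If $r\ge1$, then (C.1) gives $\tau|\langle B,\kappa\rangle|\le(\sqrt2+1)\zeta r$.

Suppose $r<1$. The identity $P_{g,2}a_ia_jP_{g,2}=|g\rangle\langle g|a_ia_j$ shows that $u_{ij}=\langle g|a_ia_j\rho|g\rangle$. Since $t\ge2$ and $B\perp\widehat u$,

$$|\langle g|QP\rho|g\rangle|=|\langle B,u\rangle|\le\zeta r .$$

By Lemma 2(a), $\big\||h\rangle\langle h|-|g\rangle\langle g|\big\|_1\le2r$. Therefore

$$|\langle h|QP\rho|h\rangle|\le\zeta r+2r\,e(Q)\le(1+2\sqrt2)\zeta r.$$

Now apply the first inequality in (C.1). In both cases, the supremum over $B$ yields

$$\operatorname{dist}(\kappa,V_1)\le5\zeta r/\tau.\tag{C.2}$$

*The matrix $\gamma$ when $r\ge1/\zeta$.* Take $Q=T(B)$. Substituting $a_ia_k^\dagger=\delta_{ik}-a_k^\dagger a_i$ into $Q^\dagger Q$ gives

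$$e(Q)^2=\operatorname{tr}(BSB^\dagger)+\langle B,M'B\rangle .$$

We have $0\preceq S\preceq I$. For a unit $B\perp V_2$, it follows that

$$e(Q)^2\le1+2\zeta^2r^2\le3\zeta^2r^2.$$

Thus (C.1) gives $\operatorname{dist}(\gamma,V_2)\le(\sqrt3+1)\zeta r/\tau$.

*The matrix $\gamma$ when $r<1/\zeta$.* Take a unit $B$ with $B=B(I-\Pi)$. Write $T(B)=\sum_ia_i^\dagger\ell_i$, where $\ell_i=\sum_j\overline{B_{ij}}a_j$. By Cauchy–Schwarz,

$$|\langle h|T(B)P\rho|h\rangle|\le\Big(\sum_i\|a_ih\|^2\Big)^{1/2}\Big(\sum_i\|\ell_iP\rho^{1/2}\|_F^2\Big)^{1/2}\le r\sqrt{\operatorname{tr}(BSB^\dagger)}.$$

Since $(I-\Pi)S(I-\Pi)\preceq3\zeta^2I$, the right side is at most $\sqrt3\,\zeta r$. The first inequality in (C.1) gives

$$\|\gamma(I-\Pi)\|_F\le(\sqrt3+1)\zeta r/\tau.$$

As $\gamma$ is Hermitian, $\|\gamma-\Pi\gamma\Pi\|_F^2\le2\|\gamma(I-\Pi)\|_F^2$. So in both ranges of $r$,

$$\operatorname{dist}(\gamma,V_2)\le5\zeta r/\tau.\tag{C.3}$$

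*Conclusion.* By (C.2) and (C.3), the pair $(\kappa,\gamma)$ is within $8\zeta r/\tau=\delta r/4$ of its projection onto $V_1\times V_2$. That projection has norm at most $r$. Some grid point is therefore within $\delta r/2$ of $(\kappa,\gamma)$, and Lemma 1 completes the proof. ∎

### C.3 Proof of Theorem 2

Assume that all estimates have their stated accuracy. We show by induction that every target is within distance $r$ of the current list. This holds initially, because all distances are at most $\sqrt n$.

*Pruning preserves the cover.* Consider a round of the first loop. Put $s=\delta r\ge1$ and $P_g=P_{g,16s^2/\tau}$. By Theorem 1, each target $h$ is within $s$ of some candidate $g$. Markov's inequality and Lemma 2(a) give $\|(I-P_g)h\|^2\le\tau/16$. Hence

$$\sqrt{\operatorname{tr}(\rho P_g)}\ge\|\rho^{1/2}P_gh\|\ge\|\rho^{1/2}h\|-\sqrt\tau/4\ge3\sqrt\tau/4 .$$

So $\operatorname{tr}(\rho P_g)\ge9\tau/16$, and $g$ is not discarded. By maximality, some returned state is within

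$$s+192s\tau^{-3/2}\le r/2$$

of $h$.

*Pruning bounds the list.* Let $g_1,\dots,g_p$ be the returned states. Each has $\operatorname{tr}(\rho P_{g_j})\ge\tau/4$. Lemma 2(c) gives $\|P_{g_i}P_{g_j}\|\le\tau/8$ for $i\ne j$.

The operator $\sum_jP_{g_j}$ has the same norm as the block matrix $(P_{g_i}P_{g_j})_{ij}$, and that norm is at most $1+p\tau/8$. Therefore $p\tau/4\le1+p\tau/8$, which gives $p\le8/\tau$.

*The second loop.* Theorem 1 preserves the cover directly. The loop starts with $r<1/\delta$, so it has at most $2+\log_2(1/\varepsilon)$ rounds. Since $\zeta=\tau^{5/2}/12800$, each round multiplies the list size by at most $\exp(C\tau^{-31})$. The final list thus has at most $(2/\varepsilon)^{C\tau^{-31}}$ members.

*Cost.* The first loop has $O(\log n)$ rounds, each with at most $\exp(C\tau^{-31})$ candidates. Every call to Refine has $r\ge\varepsilon$. Use fresh copies for each estimate, and divide $\beta$ by the total number of estimates. The union bound and Theorem 1 then give (5). ∎

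### C.4 Proof of Corollary 1

By Lemma 4, a maximizer is a target. Run the algorithm with accuracy $\varepsilon/4$. By Lemma 2(a), the list contains a state of fidelity at least $\mathrm{OPT}-\varepsilon/4$. Estimate each listed fidelity to within $\varepsilon/4$, and return the state with the largest estimate. ∎

### C.5 Proof of Corollary 2

We use the threshold search of Bădescu and O'Donnell (2021). Given projectors $E_1,\dots,E_p$, a threshold $\theta$ and a tolerance $\xi$, it does one of two things:

- it returns an index $j$ with $\operatorname{tr}(\rho E_j)>\theta-\xi$; or
- it reports that $\operatorname{tr}(\rho E_j)\le\theta$ for all $j$.

It errs with probability at most $\beta$ and uses $\mathrm{poly}(\log p,1/\xi,\log(1/\beta))$ copies. For each $j$ in turn, it coherently compares a noisy count of the copies accepted by $E_j$ with a threshold. For our projectors, its time is therefore $p$ times a polynomial in $n$ and the number of copies.

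Take $\tau=\varepsilon$ and make three changes to the algorithm.

1. Implement Prune by repeated searches with $\theta=\tau/2$ and $\xi=\tau/4$. Each search runs over the candidates at distance at least $192s\tau^{-3/2}$ from all states already selected. Stop at the first negative report. Selected states have $\operatorname{tr}(\rho P_g)>\tau/4$, and every candidate with $\operatorname{tr}(\rho P_g)\ge9\tau/16$ is covered. These are the only properties used in Section C.3.

2. Replace the second loop by a single call to $\mathrm{Refine}(g,r,\varepsilon\delta/4)$ for each remaining $g$. This gives distance at most $\varepsilon/4$ with $2^{\mathrm{poly}(1/\varepsilon)}$ candidates.

3. Select the output by searches on the projectors $|g\rangle\langle g|$ with $\xi=\varepsilon/4$. Lower $\theta$ from $1$ in steps of $\varepsilon/4$ until an index is returned. Its fidelity is within $\varepsilon/2$ of the best in the list. If the list is empty, return the vacuum.

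There are $O(\varepsilon^{-1}\log(2n))$ searches and calls to Refine. Each uses $\mathrm{poly}(n,1/\varepsilon)$ copies, and a union bound completes the proof. ∎

### C.6 Proof of Corollary 3

Let $f_i$ be the standard annihilation operators. Measure the particle number in each group and forget the outcomes. The resulting state $\bar\rho$ has the same fidelity as $\rho$ with every member of $\mathcal S$.

Let $h$ maximize the fidelity over $\mathcal S$. We show that $h$ is stationary for $\bar\rho$, which is an instance of symmetric criticality (Palais, 1979). Let $\mathfrak g$ be spanned by $I$ and the $f_i^\dagger f_j$ with $i,j$ in the same group. This space contains $N_h$ and is closed under adjoints and commutators. Its Hermitian elements generate unitaries that preserve $\mathcal S$. Lemma 4 therefore gives (3) on $\mathfrak g$.

Every other nonzero normal-ordered quadratic monomial in the $f_i,f_i^\dagger$ changes the particle number of some group. The vectors $h$ and $\bar\rho h$ lie in the same joint eigenspace of these numbers. Both sides of (3) thus vanish for such a monomial, so $h$ is stationary.

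Running the algorithm on $\bar\rho$ now gives a list containing some $g$ with $d(g,h)\le\varepsilon/4$. Relative to the vacuum, members of $\mathcal S$ are exactly the states with $\kappa=0$ and $\gamma$ a block-diagonal projector with ranks $k_\ell$. A nearest member of $\mathcal S$ to $g$ is obtained from the top $k_\ell$ eigenvectors of each diagonal block of the matrix $\gamma$ of $g$.

Round every listed state in this way. The rounding of $g$ is within $\varepsilon/2$ of $h$. Selecting among the rounded states as in Section C.4 or C.5 loses at most a further $\varepsilon/2$ in fidelity. ∎
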